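\documentclass[11pt,leqno,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{A\arabic{theoremA}}
\newtheorem{theoremB}{Theorem}
\renewcommand{\thetheoremB}{B\arabic{theoremB}}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ww}{\mathtt{w}}
\newcommand{\cost}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\dist}{dist}

\title{\bf Extensive chaos in Hamiltonian lattices:\\
Topological entropy of weakly coupled anharmonic oscillators in large volume}
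\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an autonomous Hamiltonian lattice of $N$ identical anharmonic oscillators, each with one degree of freedom, with a nearest-neighbor coupling of strength $\eps$. Under an explicit condition on the averaged coupling, we prove that the topological entropy on an energy level is at least $c\sqrt{\eps}\,N$ for all $0<\eps\le\eps_0$, where $c$ and $\eps_0$ do not depend on $N$. We also prove that the infinite lattice has positive space-time entropy in every dimension. As applications, the entropy of the discrete nonlinear Schr\"odinger equation at large mass density $\rho$ is of exact order $\sqrt{\rho}\,N$, and the entropy of the rotor and $\phi^4$ lattices at large energy density is of exact order $N$.
\end{abstract}

\noindent{\small Keywords: space-time chaos, topological entropy, Hamiltonian lattice, homoclinic loop, discrete nonlinear Schr\"odinger equation}

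\tableofcontents

\section{Introduction}

\subsection{Background}

Consider a system of $N$ identical units, each of which interacts with a bounded number of neighbors. Its chaos is called \emph{extensive} if the entropy of the flow is proportional to $N$ when $N\to\infty$ with the coupling and the energy per site kept fixed. The counterpart for the infinite system is \emph{space-time chaos}: the number of distinguishable solutions in a space-time box is exponential in the volume of the box. The question of extensivity goes back to Ruelle \cite{Rue82}; see also Sinai \cite{Sin96}. For Hamiltonian chains, extensivity was observed numerically by Livi, Politi and Ruffo \cite{LPR86}, and it is commonly assumed in statistical mechanics.

Proofs exist in several other settings. Sinai and Chernov \cite{SC82} treated the gas of hard spheres, where the collisions produce hyperbolicity. Bunimovich and Sinai \cite{BS88} treated weakly coupled expanding maps, and coupled symplectic maps can be handled by the anti-integrable limit \cite{AA90}. For dissipative equations, positive space-time entropy was obtained by Mielke and Zelik \cite{MZ09} under periodic forcing, and by Turaev and Zelik \cite{TZ10} for an autonomous Ginzburg--Landau equation. The paper \cite{TZ10} is the closest to ours. It proves positive space-time entropy for weakly coupled \emph{flows} that have hyperbolic sets, although every unit then has a neutral direction, namely its phase.

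The standard conservative models, such as the discrete nonlinear Schr\"odinger equation (DNLS), the rotor lattice and the Klein--Gordon lattice, lie outside this theory. Their units are integrable. One can group the units into chaotic clusters, but the energy of each cluster is then a further neutral variable. Nothing holds it in place, and over a long time an arbitrarily weak coupling may carry the cluster out of its chaotic regime. Melnikov's method gives homoclinic chaos for a few sites, for example for a DNLS dimer that is weakly attached to a third site \cite{HGJ95}; see the survey \cite{EJ03}. Orbits that transfer energy along a pendulum lattice were constructed in \cite{KLS14}. For long chains, the physical picture due to Basko \cite{Bas11} and to Mulansky, Ahnert, Pikovsky and Shepelyansky \cite{MAPS11} is that chaos is produced by resonant triples of sites, at a rate proportional to the square root of the coupling. To our knowledge, no lower bound linear in $N$ has been proved for the entropy of any of these three models, even for the topological entropy.

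Here we prove such a bound for the topological entropy, with the square-root law, for a class of lattices that contains all three.

\subsection{Problem setting and results}

Let $\Lambda$ be a graph with $N$ vertices, called sites. We write $n\sim m$ for adjacent sites, and a sum over $n\sim m$ counts each edge once. Let $\T=\R/2\pi\Z$ and consider the system $\dot\theta_n=\partial H/\partial I_n$, $\dot I_n=-\partial H/\partial\theta_n$ with
\begin{equation}\label{H}
H=\sum_{n}\big[h(I_n)+\eps\, w(I_n,\theta_n)\big]+\eps\sum_{n\sim m}W(I_n,\theta_n,I_m,\theta_m),\qquad \theta_n\in\T .
\end{equation}
The actions range over an open interval, the functions $h$, $w$, $W$ are $\mathcal C^\infty$-smooth, and $W$ is symmetric in the two sites. Fix a compact interval $\mathcal I$ of actions and an interior point $I_*$ of $\mathcal I$.

\begin{assumption}\label{as1}
The graph $\Lambda$ is connected, contains no triangles, has $N\ge3$ sites, and all its degrees are at most $\Delta$.
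\end{assumption}

Boxes in $\Z^d$ and discrete tori $(\Z/L\Z)^d$ with $L\ge4$ are examples.

\begin{assumption}\label{as2}
$h'(I_*)\neq0$ and $h''(I_*)\neq0$.
\end{assumption}

Two oscillators with equal frequencies feel each other through the even function
\[
\overline W(\varphi)=\frac1{2\pi}\int_0^{2\pi}W(I_*,\theta,I_*,\theta+\varphi)\,d\theta .
\]

\begin{assumption}\label{as3}
The sum $\overline W(\varphi)+\overline W(\varphi+\pi)$ is constant, and $\overline W''(\varphi)\ne0$ for $|\varphi|<\pi/2$.
\end{assumption}

This holds if $\overline W$ is a constant plus a non-zero multiple of $\cos\varphi$. It also holds for harmonically coupled particles in any even single-well potential (see Appendix \ref{appB}).

\subsubsection{Dynamics on a finite lattice}

Denote by $\mathcal K_\Lambda$ the compact invariant set formed by the orbits with $I_n(t)\in\mathcal I$ for all $n\in\Lambda$ and all $t\in\R$.

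\begin{theoremA}\label{A1}
Let Assumptions \ref{as1}--\ref{as3} hold. There exist $c>0$ and $\eps_0>0$, depending only on $h,w,W,I_*,\mathcal I$ and $\Delta$, such that
\[
\htop\big(\mathcal K_\Lambda\cap\{H=E\}\big)\ \ge\ c\sqrt\eps\,N
\]
whenever $0<\eps\le\eps_0$ and $|E/N-h(I_*)|\le\eps_0$. If $\sum_nI_n$ is a first integral, the same bound holds on $\mathcal K_\Lambda\cap\{\sum_nI_n=NI_*\}$.
\end{theoremA}

The essential point is that $\eps_0$ is independent of $N$, so the volume can go to infinity at a fixed coupling.

\subsubsection{Dynamics on the infinite lattice}

For $\Lambda=\Z^d$ the equations of motion still make sense. Let $\mathcal K$ be the set of their solutions with $I_n(t)\in\mathcal I$ for all $n$ and $t$. Measure the distance between two solutions by the largest difference of their actions and angles over $n\in\{1,\dots,L\}^d$ and $t\in[0,T]$. Let $\mathcal N(r,L,T)$ be the least number of sets of diameter less than $r$ that cover $\mathcal K$. The \emph{space-time entropy} is
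\[
h_{\mathrm{st}}(\mathcal K)=\lim_{r\to0}\ \liminf_{L,T\to\infty}\frac{\log\mathcal N(r,L,T)}{L^d\,T}.
\]

\begin{theoremA}\label{A2}
Let Assumptions \ref{as2} and \ref{as3} hold, and let $d\ge1$. There is $c>0$ such that $h_{\mathrm{st}}(\mathcal K)\ge c\sqrt\eps$ for all sufficiently small $\eps>0$.
\end{theoremA}

\subsection{Schr\"odinger, rotor and Klein--Gordon lattices}

In this section $\Lambda$ is any graph satisfying Assumption \ref{as1}. The positive constants $c,C,\rho_0,e_0,\eps_0$ depend on $\Lambda$ only through $\Delta$.

The DNLS equation, also known as the classical Bose--Hubbard model, is
\begin{equation}\label{dnls}
i\dot\psi_n=\sum_{m:\,m\sim n}(\psi_n-\psi_m)\pm|\psi_n|^2\psi_n .
\end{equation}

\begin{theoremB}\label{B1}
For either sign in \eqref{dnls} and every $\rho\ge\rho_0$, the flow on the sphere $\sum_n|\psi_n|^2=\rho N$ satisfies
\[
c\sqrt\rho\,N\le\htop\le C\sqrt\rho\,N .
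\]
\end{theoremB}

In particular, the order $\sqrt\eps\,N$ in Theorem \ref{A1} cannot be improved. Next, the rotor (or $XY$) lattice has the Hamiltonian
\begin{equation}\label{rotor}
H=\sum_n\tfrac12p_n^2+\sum_{n\sim m}\big(1-\cos(\theta_n-\theta_m)\big).
\end{equation}

\begin{theoremB}\label{B2}
For every $e\ge e_0$, the flow of \eqref{rotor} on $\{H=eN\}$ satisfies $cN\le\htop\le CN$, with $c$ and $C$ independent of $e$.
\end{theoremB}

Finally, the Klein--Gordon lattice has the Hamiltonian
\begin{equation}\label{KG}
H=\sum_n\big[\tfrac12p_n^2+\Phi(q_n)\big]+\frac\eps2\sum_{n\sim m}(q_n-q_m)^2 .
\end{equation}

\begin{theoremB}\label{B3}
Consider the flow of \eqref{KG} on $\{H=eN\}$.
\begin{enumerate}[(i)]
\item Let $\Phi$ be smooth, even and unbounded, with $\Phi(0)=0$ and $\Phi'(q)>0$ for $q>0$. Suppose that the period of the uncoupled oscillator, as a function of its energy, has a non-zero derivative at $e>0$. Then $\htop\ge c\sqrt\eps\,N$ for $0<\eps\le\eps_0$, where $c$ and $\eps_0$ depend on $\Phi$ and $e$.
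\item Let $\eps=1$ and $\Phi(q)=\frac14q^4+\frac a2q^2$ with a fixed $a\in\R$. Then $cN\le\htop\le C\sqrt e\,N$ for every $e\ge e_0$.
\end{enumerate}
\end{theoremB}

In each of these regimes, Theorem \ref{A2} gives space-time chaos on $\Z^d$. By the variational principle, the finite systems have ergodic invariant measures whose Kolmogorov--Sinai entropy is of order $N$. We make no claim about the entropy of the Gibbs measure. The Fermi--Pasta--Ulam--Tsingou chain is not covered either, since it has no weak-coupling regime.

\subsection{The method and the plan of the paper}

We divide the lattice into cells, which are single sites or triples of consecutive sites. The sites of a triple get the same frequency, and adjacent cells get different frequencies. After averaging, a triple is a mechanical system on $\T^2$ with a $\Z_2$-symmetry and a saddle equilibrium with real eigenvalues, together with a free phase. Chaos near homoclinic loops of such a saddle goes back to Turaev and Shilnikov \cite{TS89}, and variational constructions were given by Bolotin and Rabinowitz \cite{BR98} and by Berti and Bolle \cite{BB98}. We use the symmetry in place of a transversality condition. It yields a disc $D\subset\T^2$ that nearly minimal paths avoid, and two nearly minimal loops at the saddle that pass on different sides of $D$.

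The difficulty is to let all the triples follow independent sequences of these loops for an unlimited time. In the spirit of Mather \cite{Mat93}, one would minimize the action with a prescribed homotopy class in $\T^2\setminus D$ for every triple. However, with the classes fixed, the weak forces between cells can accumulate, and we have no bound on the momenta. We therefore do not impose the classes. We minimize over all classes and add a small \emph{penalty}, proportional to an edit distance between the actual class and the desired one. The penalty is locally constant, so it does not change the equations of motion. A local modification of the path changes it only slightly, and this gives bounds on the momenta that are uniform in $N$ and in time. The minimizer may disobey the prescription, but only in a small fraction of space-time. Hence exponentially many different orbits remain.

Section \ref{sec2} deals with one triple. In Section \ref{sec3} we introduce the penalized action and prove Theorems \ref{A1} and \ref{A2}. The reduction of \eqref{H} to the form used there is carried out in Appendix \ref{appA}. Theorems \ref{B1}--\ref{B3} are proved in Appendix \ref{appB}, and the properties of the edit distance in Appendix \ref{appC}.

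\section{Analysis of a resonant triple}\label{sec2}

\subsection{Set-up and notations}

Let $V$ be a smooth, even, $2\pi$-periodic function such that
\begin{equation}\label{V}
V(0)=0,\qquad V(\varphi)+V(\varphi+\pi)=\mathrm{const},\qquad V''(\varphi)>0\ \text{ for }|\varphi|<\pi/2 .
\end{equation}
Then $f=V'$ is odd, $f(\pi-\varphi)=f(\varphi)$, and $f$ increases on $[-\pi/2,\pi/2]$. Thus $f(\varphi)$ is a strictly increasing odd function of $\sin\varphi$, and $V>0$ outside $2\pi\Z$.

For three angles $\theta_1,\theta_2,\theta_3$ put
\[
\varphi=(\varphi_1,\varphi_2)=(\theta_2-\theta_1,\theta_3-\theta_2),\qquad
u=\frac{\varphi_1+\varphi_2}2,\qquad v=\frac{\varphi_1-\varphi_2}2,
\]
and $U(\varphi)=V(\varphi_1)+V(\varphi_2)$. For lifts of the angles to $\R$, let $X=(\theta_1+\theta_2+\theta_3)/3$. For every $\nu\in\R$,
\begin{equation}\label{split}
\frac12\sum_{i=1}^3(\dot\theta_i-\nu)^2+U=\frac32(\dot X-\nu)^2+L_0,
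\qquad L_0=\dot u^2+\frac13\dot v^2+U .
\end{equation}
The Euler--Lagrange equations of $L_0$ are
\begin{equation}\label{EL}
\ddot\varphi_1=2f(\varphi_1)-f(\varphi_2),\qquad \ddot\varphi_2=2f(\varphi_2)-f(\varphi_1).
\end{equation}
In particular,
\begin{equation}\label{sign}
\tfrac23\ddot v=\partial_vU=f(u+v)-f(u-v)\quad\text{has the sign of }\ \cos u\,\sin v .
\end{equation}
So a solution that has $v\in\pi\Z$ and $\dot v=0$ at one moment has constant $v$. The Lagrangian $L_0$ is invariant under time reversal, under translations of $\varphi$ by $2\pi\Z^2$, and under the maps $u\mapsto-u$, $v\mapsto-v$ and $(u,v)\mapsto(\pi-u,\pi-v)$. By \emph{folding} a path we mean replacing $v$ by the distance from $v$ to $2\pi\Z$. Folding preserves the action and puts the path into the strip $0\le v\le\pi$.

Two points of the $\varphi$-torus play a special role: the equilibrium $O=(0,0)$, which is the only zero of $U$, and the point $P=(\pi,\pi)$. Their lifts are the points $(u,v)=(i\pi,j\pi)$ with $i+j$ even and odd, respectively. All paths below are of Sobolev class $H^1$.

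For $x,y\in\R^2$, let $d_0(x,y)$ be the infimum of $\int L_0\,dt$ over paths from $x$ to $y$ of arbitrary duration. Let $\Pi_j=\{u=j\pi\}$ and $\ell=d_0(\Pi_0,\Pi_1)$. By periodicity, $d_0(\Pi_j,\Pi_{j+1})=\ell$ for all $j$. We have $\ell>0$, because $L_0\ge2\sqrt U|\dot u|$ and $U$ is bounded away from zero for $\pi/4\le u\le3\pi/4$. Paths along the line $\varphi_2=0$, where $L_0=\frac13\dot\varphi_1^2+V(\varphi_1)$, show that
\begin{equation}\label{ell}
\ell\le\frac2{\sqrt3}\int_0^{2\pi}\sqrt V\,d\varphi .
\end{equation}
Define
\[
S(x)=j\ell+\min\{\ell,\ d_0(x,\Pi_j)\}\qquad\text{for }\ j\pi\le u(x)\le(j+1)\pi .
\]
The two definitions on $\Pi_j$ agree and give $S=j\ell$. The inequality $|S(y)-S(x)|\le d_0(x,y)$ holds within each closed strip. It then holds for all $x,y$, since a path can be cut where it first meets each of the intermediate lines. In particular, $S$ is Lipschitz. Also, $S$ increases by $\ell$ when $\varphi_1$ or $\varphi_2$ increases by $2\pi$.

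\begin{definition}
The \emph{cost} of a path $\varphi$ in $\T^2$ on an interval $Y=[t_1,t_2]$ is
\[
\cost(\varphi;Y)=\int_YL_0\,dt-S(\varphi(t_2))+S(\varphi(t_1)),
\]
computed on any lift of the path. A path defined on $\R$ is \emph{calibrated} if its cost vanishes on every interval.
\end{definition}

The terminology is that of weak KAM theory. The cost is non-negative and additive in $Y$. Since $S$ is Lipschitz, there is a constant $C_1$ such that
\begin{equation}\label{kin0}
\int_Y|\dot\varphi|^2dt\le C_1\big(\cost(\varphi;Y)+|Y|\big),
\end{equation}
and such that a segment of length $r\le1$ with one end at $O$, traversed uniformly in unit time in either direction, costs at most $C_1r$.

\subsection{Orbits of zero cost}

A calibrated path minimizes the action between any two of its points, with free duration. Hence it solves \eqref{EL} and has zero energy: $\dot u^2+\frac13\dot v^2=U$. If it is not constant, it never passes through $O$, and along it $dS/dt=2U>0$.

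\begin{lemma}\label{noP}
No calibrated path passes through $P$.
\end{lemma}

\begin{proof}
Suppose that a calibrated path is at $(u,v)=(0,\pi)$ when $t=0$. For small $t>0$ we have $0<S(\varphi(t))<\ell$. Therefore $0<u(t)<\pi$, and the action on $[0,t]$ equals $d_0(\varphi(t),\Pi_0)$. Varying the initial point along $\Pi_0$ gives $\dot v(0)=0$. Hence $v\equiv\pi$ and $\dot u=\sqrt{2V(\pi+u)}$, so $u$ increases to $\pi$ as $t\to\infty$. The total increase of $S$ is
\[
\int_0^\infty2U\,dt=2\int_0^\pi\sqrt{2V(\pi+u)}\,du=\sqrt2\int_0^{2\pi}\sqrt V\,d\varphi .
\]
By \eqref{ell} this exceeds $\ell$. But $S\le\ell$ for $u\le\pi$, a contradiction.
\end{proof}

\begin{lemma}\label{nocross}
The lift of a calibrated path cannot meet two consecutive lines $\Pi_j$ and $\Pi_{j+1}$.
\end{lemma}

\begin{proof}
Suppose it does. After a translation we get a path on $[0,t_1]$ from $\Pi_0$ to $\Pi_1$, with action $\ell$, which avoids the lifts of $O$ and has $0<u<\pi$ on $(0,t_1)$. Fold it. The folded path has the same properties, so it minimizes the action among all paths from $\Pi_0$ to $\Pi_1$. It is therefore a solution of \eqref{EL} with zero energy and $\dot v(0)=\dot v(t_1)=0$.

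If $v\in\{0,\pi\}$ at some moment, then $\dot v=0$ at that moment, and $v$ is constant. One of the endpoints is then $(u,v)=(0,0)$ or $(\pi,\pi)$, which is excluded. Thus $0<v<\pi$ on $[0,t_1]$. With $v_0=v(0)$, we have
\[
\varphi_1(0)=v_0,\qquad\varphi_2(0)=-v_0,\qquad\dot\varphi_2(0)=\dot u(0)=\sqrt{2V(v_0)} .
\]

For small $t>0$ the path lies in the triangle $\{u>0,\ \varphi_1<\pi,\ \varphi_2<0\}$. In this triangle $u<\pi/2$, $f(\varphi_1)>0$ and $f(\varphi_2)<0$. Let $t'$ be the first exit time. We claim that $\varphi_2(t')<0$. Indeed, $\varphi_2$ is concave on $[0,t']$ by \eqref{EL}. If $\varphi_2(t')=0$, then $\dot\varphi_2\ge0$ on $[0,t']$, and so
\[
\frac d{dt}\Big(\frac12\dot\varphi_2^2-2V(\varphi_2)\Big)=-\dot\varphi_2\,f(\varphi_1)\le0 .
\]
The expression in parentheses equals $-V(v_0)<0$ at $t=0$ and is non-negative at $t'$. This contradiction proves the claim. It follows that $\varphi_1(t')=\pi$, whence $u(t')<\pi/2<v(t')$.

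Let $t_a$ and $t_b$ be the first and the last moment at which $u=\pi/2$. By \eqref{sign} and $\dot v(0)=0$, the function $v$ increases on $[0,t_a]$. Hence $v(t_a)>\pi/2$. The same argument, applied to the path $(\pi-u(t_1-t),\pi-v(t_1-t))$, gives $v(t_b)<\pi/2$. In particular, $t_a<t_b$.

Now replace $v$ by $\min\{v,\pi/2\}$ on $[0,t_a]$ and by $\max\{v,\pi/2\}$ on $[t_b,t_1]$. By \eqref{sign}, this does not increase $L_0$. The two modified pieces meet at $(u,v)=(\pi/2,\pi/2)$, so the piece over $(t_a,t_b)$, which has positive action, can be removed. We obtain a path from $\Pi_0$ to $\Pi_1$ with action less than $\ell$, which is impossible.
\end{proof}

\subsection{A barrier and two loops of small cost}

\begin{lemma}\label{barrier}
\begin{enumerate}[(i)]
\item There exist $\tau_0\ge2$, $\beta\in(0,1)$ and an open round disc $D\subset\T^2$ of radius less than $1$ centered at $P$, such that $\cost(\varphi;[-\tau_0,\tau_0])\ge\beta$ for every path with $\varphi(0)\in\overline D$.
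\item For all $r>0$ and $M>0$ there exists $\tau_1(r,M)$ such that every path of duration $\tau_1(r,M)$ that stays at distance at least $r$ from $O$ has cost greater than $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider paths $\varphi^{j}$ on $[-j,j]$ whose costs tend to zero. By \eqref{kin0}, a subsequence converges locally uniformly and weakly in $H^1_{\mathrm{loc}}$. The cost is lower semicontinuous under this convergence, so the limit is calibrated.

If (i) fails, we can choose the paths with $\varphi^j(0)\to P$, contrary to Lemma \ref{noP}. If (ii) fails for some $r$ and $M$, there are arbitrarily long paths of cost at most $M$ at distance at least $r$ from $O$. Cutting them into pieces gives paths $\varphi^j$ as above. Along the limit, $dS/dt=2U$ is bounded away from zero. Hence $S$ and $u$ are unbounded, contrary to Lemma \ref{nocross}.
\end{proof}

From now on $D$, $\tau_0$ and $\beta$ are fixed. The group $\mathbb F=\pi_1(\T^2\setminus D,O)=\pi_1(\T^2\setminus\{P\},O)$ is free. Its generators $A$ and $B$ are the classes of the loops $t\mapsto(t,0)$ and $t\mapsto(0,t)$, $0\le t\le2\pi$, in the coordinates $\varphi$.

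\begin{lemma}\label{loops}
For every $\mu>0$ there exist two loops in $\T^2\setminus D$, based at $O$ and of the same duration $t_\mu\ge2$, which represent $AB$ and $BA$ and have cost at most $\mu$.
\end{lemma}

\begin{proof}
Choose $r\le1$ with $2C_1r\le\mu/2$, and let $0<\mu'<\min\{1,\mu/4\}$. Take a folded path from $\Pi_0$ to $\Pi_1$ with action less than $\ell+\mu'$. Its duration $t_1$ is at least $\pi^2/(\ell+1)$. Continue it by
\[
(u,v)(t_1+t)=\big(2\pi-u(t_1-t),\,v(t_1-t)\big),\qquad 0\le t\le t_1,
\]
and then by $(u,v)(t+2t_1)=(u(t)+2\pi,v(t))$. The result is periodic on $\T^2$, and its cost over one period is less than $2\mu'$. So its cost on an interval of any fixed length tends to zero with $\mu'$. By Lemma \ref{barrier}, for small $\mu'$ the path avoids $D$ and comes within distance $r$ of $O$.

Take one period that starts at such a moment, and join both ends to $O$ by segments. This gives a loop of cost at most $\mu$. Its lift lies in the strip $0\le v\le\pi$ and joins a lift $(u_0,v_0)$ of $O$ to $(u_0+2\pi,v_0)$. The lifts of $P$ in this strip lie on its boundary, so the strip remains simply connected when they are removed. Therefore the loop is homotopic to the broken line through $(u_0+\pi,\pi-v_0)$. This broken line represents $AB$ if $v_0=0$ and $BA$ if $v_0=\pi$. The symmetry $\varphi_1\leftrightarrow\varphi_2$ preserves $D$, the action and the increment $2\ell$ of $S$, and it gives the second loop.
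\end{proof}

\section{Analysis of a lattice of resonant triples}\label{sec3}

\subsection{Set-up and notations}

Suppose that $\Lambda$ is partitioned into \emph{cells}. Each cell is either a single site or a \emph{triple}, that is, a path on three sites. Suppose that the number $k$ of triples satisfies
\[
k\ge\kappa N,\qquad\kappa=1/(3+6\Delta).
\]
For a triple $\cc$ we write $\varphi^\cc,u^\cc,X^\cc$ for the variables of Section \ref{sec2}. Let $\nu_n$ be real numbers that are constant on each cell, and let $\alpha$ range over all sites and edges. We study the Hamiltonian
\begin{equation}\label{NF}
\widehat H(p,\theta)=\sum_n\Big(\nu_np_n+\frac12p_n^2\Big)-\sum_{\text{triples}}U(\varphi^\cc)+\sum_\alpha\big[F_\alpha(\theta)+G_\alpha(p,\theta)\big]
\end{equation}
on $\R^N\times\T^N$. The functions $F_\alpha$ and $G_\alpha$ are smooth and depend only on the variables at the sites of $\alpha$. We assume that
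\begin{equation}\label{N1}
\|F_\alpha\|_{\mathcal C^1}\le M_F,\qquad\|G_\alpha\|_{\mathcal C^2}\le\delta,
\end{equation}
and that for every path $\theta$ on an interval $Y$ of length at least $1$,
\begin{equation}\label{N2}
\Big|\int_YF_\alpha(\theta)\,dt\Big|\le\delta\Big(|Y|+\sum_{n\in\alpha}\int_Y(\dot\theta_n-\nu_n)^2dt\Big).
\end{equation}
The functions $F_\alpha$ need not be small. Condition \eqref{N2} says that they oscillate rapidly along paths with velocity close to $\nu$. The main result of this section is the following.

\begin{proposition}\label{main}
There exist $\delta,\zeta,\lambda,r_0>0$, depending only on $V$ and $\Delta$, and $R>0$, depending also on $M_F$, with the following property. If \eqref{N1} and \eqref{N2} hold, then there are arbitrarily large $T$ for which system \eqref{NF} has at least $e^{\lambda NT}$ solutions on $[0,T]$ such that
\begin{enumerate}[(i)]
\item each of them satisfies $\widehat H=\zeta N$, $\sum_np_n(0)=0$ and $|p_n(t)|\le R$ for all $n$ and $t$;
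\item for any two of them, some angle $\theta_n(t)$ differs by at least $r_0$ on $\T$.
\end{enumerate}
\end{proposition}

In the proof, $C$ and $C_i$ denote constants that depend only on $V$ and $\Delta$. Since every site belongs to at most $\Delta+1$ of the sets $\alpha$, the Hessian of $\widehat H$ in $p$ is within $C\delta$ of the identity. We take $C\delta\le1/2$. The flow is then the Euler--Lagrange flow of the smooth Lagrangian
\[
L(\theta,\dot\theta)=\max_p\big(p\cdot\dot\theta-\widehat H(p,\theta)\big),
\]
which is uniformly convex and of quadratic growth in $\dot\theta$. Note that if two Hamiltonians differ by at most a constant in absolute value, then their Lagrangians differ by at most the same constant.

Define the \emph{cost of a cell} on an interval $Y$ by
\[
a_\cc(\theta;Y)=
\begin{cases}
\frac12\int_Y(\dot\theta_n-\nu_n)^2dt&\text{if }\cc=\{n\},\\[1mm]
\frac32\int_Y(\dot X^\cc-\nu_\cc)^2dt+\cost(\varphi^\cc;Y)&\text{if $\cc$ is a triple},
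\end{cases}
\]
where $\nu_\cc$ is the common value of $\nu_n$ on $\cc$. By \eqref{split} and \eqref{kin0},
\begin{equation}\label{kin}
\sum_{n\in\cc}\int_Y(\dot\theta_n-\nu_n)^2dt\le C\big(a_\cc(\theta;Y)+|Y|\big).
\end{equation}

We compare homotopy classes by means of the cancellation norm of Brandenbursky, Gal, K\k{e}dra and Marcinkowski \cite{BGKM16}. For a word $g$ in $A^{\pm1},B^{\pm1}$, let $\|g\|$ be the least number of letters that must be deleted to leave a word representing the identity. Let $\deg g$ be the sum of the exponents in $g$. The next lemma is proved in Appendix \ref{appC}.

\begin{lemma}\label{norm}
The number $\|g\|$ depends only on the conjugacy class of $g$ in $\mathbb F$, and $\dist(g,g')=\|g^{-1}g'\|$ is a metric. Moreover,
\begin{enumerate}[(i)]
\item $|\deg g-\deg g'|\le\dist(g,g')$;
\item the class of a closed curve in $\T^2\setminus D$ has norm at most $C$ times the length of the curve;
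\item two words $\ww,\ww'$ in the letters $A,B$ alone can be made identical by deleting $\dist(\ww,\ww')$ letters in total.
\end{enumerate}
\end{lemma}

\subsection{The penalized action}

Let $\tau\ge2$ and $\eta\in(0,1)$ be parameters. They will be fixed in the proof of Lemma \ref{notouch}, in terms of $V$ and $\Delta$ only. Put
\[
\mu=\eta/600,\qquad\zeta=\kappa\mu/t_\mu,
\]
with $t_\mu$ from Lemma \ref{loops}. The number $\delta\le\eta$ will be small compared with $\zeta$.

Let $K$ be a large integer. A \emph{prescription} $\sigma$ assigns to each triple $\cc$ a word $\ww_\cc$ made of $K$ blocks, each block being $AB$ or $BA$. There are $2^{kK}$ prescriptions.

\begin{definition}
A path $\theta:[0,T]\to\T^N$ is \emph{admissible} if $T\ge\tau$ and, for every triple $\cc$, the path $\varphi^\cc$ is a loop in $\T^2\setminus D$ based at $O$. We denote the class of this loop by $g_\cc$. The \emph{penalized action} is
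\[
\mathcal J_\sigma(\theta,T)=\int_0^T(L+\zeta N)\,dt-\ell\sum_{\text{triples}}\deg g_\cc+\eta\sum_{\text{triples}}\dist(g_\cc,\ww_\cc).
\]
\end{definition}

The duration $T$, the classes $g_\cc$ and the remaining boundary values are all free.

\begin{lemma}\label{exist}
If $\delta/\zeta$ is sufficiently small and $K$ is sufficiently large, then $\mathcal J_\sigma$ attains its minimum on admissible paths. Every minimizer satisfies
\begin{equation}\label{global}
\sum_{\text{triples}}\dist(g_\cc,\ww_\cc)\le\frac{kK}{100},\qquad
\tau<\frac KC\le T\le T_K:=\frac{6\mu K}\zeta .
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
\mathcal J^0=\sum_\cc a_\cc(\theta;[0,T])+\zeta NT+\eta\sum_{\text{triples}}\dist(g_\cc,\ww_\cc).
\]
The increment of $S$ along $\varphi^\cc$ is $\ell\deg g_\cc$. So, by \eqref{split}, we would have $\mathcal J_\sigma=\mathcal J^0$ if all $F_\alpha$ and $G_\alpha$ were zero. In general, \eqref{N1}, \eqref{N2} and \eqref{kin} give
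\begin{equation}\label{compare}
|\mathcal J_\sigma-\mathcal J^0|\le C\delta\Big(NT+\sum_\cc a_\cc(\theta;[0,T])\Big)\le\frac12\mathcal J^0,
\end{equation}
provided that $C\delta\le\zeta/2$.

Consider the path of duration $Kt_\mu$ in which each $\varphi^\cc$ runs through the loops of Lemma \ref{loops} in the prescribed order, $\dot X^\cc=\nu_\cc$ on triples, and $\dot\theta_n=\nu_n$ on single sites. For this path $\mathcal J^0\le\mu kK+\zeta NKt_\mu\le2\mu kK$. Hence $\inf\mathcal J_\sigma\le3\mu kK$.

By \eqref{compare} and \eqref{kin}, the durations and the $H^1$ norms in a minimizing sequence are bounded. Rescale the paths to $[0,1]$ and pass to a subsequence for which the durations converge and the paths converge uniformly and weakly in $H^1$. The limit is admissible, since $\T^2\setminus D$ is closed. The classes $g_\cc$ are eventually constant, and the integral is lower semicontinuous by convexity. So the limit is a minimizer.

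By \eqref{compare}, every minimizer has $\mathcal J^0\le6\mu kK$. This gives the first inequality in \eqref{global} and $T\le T_K$. By Lemma \ref{norm}(i), $\sum\deg g_\cc\ge kK$. The increment of $u^\cc$ is $\pi\deg g_\cc$, so the Cauchy--Schwarz inequality and \eqref{kin0} yield
\[
(\pi kK)^2\le kT\sum_{\text{triples}}\int_0^T(\dot u^\cc)^2dt\le Ck^2T(K+T).
\]
Therefore $T\ge K/C$, and this exceeds $\tau$ when $K$ is large.
\end{proof}

\subsection{Minimizers and their properties}

Fix a minimizer $(\theta,T)$. A \emph{window} is a closed subinterval of $[0,T]$ of length $\tau$. Let $a^*$ be the supremum of $a_\cc(\theta;Y)$ over all cells $\cc$ and all windows $Y$. It is finite because $\theta\in H^1$.

\begin{lemma}\label{surgery}
Let $\theta'$ be an admissible path on $[0,T]$ that differs from $\theta$, as a path in $\T^N$, only in one cell $\cc$ and on one window $Y$. Then
\[
a_\cc(\theta;Y)\le a_\cc(\theta';Y)+C_2\,\eta\,\big(\tau+a^*+a_\cc(\theta';Y)\big).
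\]
\end{lemma}

\begin{proof}
At most $3(\Delta+1)$ of the sets $\alpha$ meet $\cc$. Remove the corresponding terms $F_\alpha$ and $G_\alpha$ from \eqref{NF}. What remains is the sum of a Hamiltonian of the cell $\cc$ and a Hamiltonian of the other sites. Consequently,
\[
\Big|L-L_\cc-L_{\mathrm{rest}}+\sum_{\alpha\cap\cc\ne\emptyset}F_\alpha\Big|\le C\delta .
\]
Here $L_\cc$ is $\frac12(\dot\theta_n-\nu_n)^2$ for a single site and is given by \eqref{split} for a triple, while $L_{\mathrm{rest}}$ does not involve $\cc$. Outside $Y$ the values of $L$ along the two paths coincide. On $Y$ we apply \eqref{N2} and \eqref{kin} to both paths. We find that the change in the first two terms of $\mathcal J_\sigma$ differs from $a_\cc(\theta';Y)-a_\cc(\theta;Y)$ by at most $C\delta(\tau+a^*+a_\cc(\theta';Y))$.

If $\cc$ is a triple, the penalty may change too. The element $g_\cc^{-1}g'_\cc$ is conjugate to the class of the closed curve formed by the two arcs over $Y$. By \eqref{kin0}, this curve has length at most $C(\tau+a^*+a_\cc(\theta';Y))$. By Lemma \ref{norm}(ii) and the triangle inequality, the penalty changes by at most $C\eta$ times this length. The lemma follows from $\delta\le\eta$ and $\mathcal J_\sigma(\theta',T)\ge\mathcal J_\sigma(\theta,T)$.
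\end{proof}

\begin{lemma}\label{local}
There is a constant $C_0$, independent of $\tau$ and $\eta$, such that $a^*\le C_0+1$ provided that
\begin{equation}\label{eta}
C_2\,\eta\,(\tau+2C_0+2)<\beta/2 .
\end{equation}
\end{lemma}

\begin{proof}
Take a cell $\cc$ and a window $Y$. We modify the rotating angles $\theta_n-\nu_nt\in\T$, $n\in\cc$, as follows. During the first unit of time they move from their initial values to zero. They then stay at zero, and during the last unit of time they move to their final values. For a triple, the rotating angles determine the same $\varphi^\cc$ as the original ones, and the subset $\{\varphi\notin D\}$ of $\T^3$ is a compact connected manifold with boundary. Thus both motions can be made within this subset with speed at most $C$. The middle part costs nothing, so $a_\cc(\theta';Y)\le C_0$.

Lemma \ref{surgery} now gives $a^*\le C_0+C_2\eta(\tau+a^*+C_0)$. Together with \eqref{eta}, this implies $a^*\le C_0+1$.
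\end{proof}

The path $\theta'$ in this proof has, in general, a different homotopy class from $\theta$. This is the step for which the classes were left free.

\begin{lemma}\label{notouch}
The parameters $\tau$ and $\eta$ can be chosen, depending only on $V$ and $\Delta$, so that for every minimizer all the paths $\varphi^\cc$ avoid $\overline D$.
\end{lemma}

\begin{proof}
Choose $r\le1$ with $2C_1r\le\beta/4$, and let $\tau_1=\tau_1(r,C_0+1)$ be given by Lemma \ref{barrier}(ii). Fix $\tau\ge2(\tau_0+\tau_1)$ so large that
\begin{equation}\label{tau}
3\pi\sqrt{\frac{C_0+1}\tau}+\frac{3\pi^2}{2\tau}\le\frac\beta4 .
\end{equation}
Then fix $\eta$ satisfying \eqref{eta}.

Suppose that $\varphi^\cc(t_0)\in\overline D$. Extend $\varphi^\cc$ by the constant $O$ outside $[0,T]$, which adds no cost. By Lemma \ref{local}, its cost on any interval of length $\tau_1$ is at most $C_0+1$. Hence there are moments
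\[
t_-\in[t_0-\tau_0-\tau_1,\ t_0-\tau_0],\qquad t_+\in[t_0+\tau_0,\ t_0+\tau_0+\tau_1]
\]
at which $\varphi^\cc$ is within distance $r$ of $O$. Replace $t_-$ by $0$ if $t_-<0$, and replace $t_+$ by $T$ if $t_+>T$. Then $2\le t_+-t_-\le\tau$, and $\cost(\varphi^\cc;[t_-,t_+])\ge\beta$ by Lemma \ref{barrier}(i). Choose a window $Y\supset[t_-,t_+]$.

On $[t_-,t_+]$, replace $\varphi^\cc$ by the path that goes to $O$ along a segment in unit time, waits at $O$, and goes to $\varphi^\cc(t_+)$ along a segment in unit time. Its cost is at most $\beta/4$. The final value of the lift of $\varphi^\cc$ changes by some $2\pi(j_1,j_2)$ with integers $j_1,j_2$. The three angles are
\[
\theta_2=X+\tfrac13(\varphi_1-\varphi_2),\qquad\theta_1=\theta_2-\varphi_1,\qquad\theta_3=\theta_2+\varphi_2 .
\]
So their values in $\T$ at the end of $Y$ are restored if we add $\xi/\tau$ to $\dot X^\cc$ on $Y$, where $|\xi|\le\pi$ and $\xi+2\pi(j_1-j_2)/3\in2\pi\Z$. By the Cauchy--Schwarz inequality and Lemma \ref{local}, this increases $\frac32\int_Y(\dot X^\cc-\nu_\cc)^2dt$ by at most the left-hand side of \eqref{tau}.

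We have constructed an admissible path $\theta'$ with $a_\cc(\theta';Y)\le a_\cc(\theta;Y)-\beta/2$. Lemma \ref{surgery} gives $\beta/2\le C_2\eta(\tau+2C_0+2)$, which contradicts \eqref{eta}.
\end{proof}

The numbers $\tau,\eta,\mu,\zeta$ and $\delta$ are now fixed, in this order. None of them depends on $N$ or $K$.

\begin{lemma}\label{orbit}
Every minimizer is a solution of system \eqref{NF} that satisfies Proposition \ref{main}(i).
\end{lemma}

\begin{proof}
By Lemma \ref{notouch} and the inequality $T>\tau$, all small variations of $(\theta,T)$ that keep the endpoints of each $\varphi^\cc$ at $O$ are admissible. They do not change the classes $g_\cc$. Hence $(\theta,T)$ locally minimizes $\int_0^T(L+\zeta N)\,dt$ among such variations, and $\theta$ solves the Euler--Lagrange equations. Variation of $T$ gives $\widehat H=\zeta N$. Adding the same function of time to all the angles leaves every $\varphi^\cc$ unchanged, and the resulting boundary condition is $\sum_np_n(0)=0$.

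By \eqref{N1} and the equations of motion, $|\dot\theta_n-\nu_n-p_n|\le C\delta$ and $|\dot p_n|\le C(1+M_F)$. By Lemma \ref{local} and \eqref{kin}, for each $n$ every window contains a moment at which $|p_n|\le C$. Therefore $|p_n(t)|\le R:=C(1+M_F)\tau$ on $[0,T]$.
\end{proof}

\subsection{The number of distinct orbits}

\begin{proof}[Proof of Proposition \ref{main}]
Choose a minimizer for each prescription. Suppose that the minimizers for $\sigma$ and $\sigma'$ have the same list of classes $(g_\cc)$. By \eqref{global}, $\sum\dist(\ww_\cc,\ww'_\cc)\le kK/50$. Write the words of each prescription one after another, in a fixed order of the triples. This gives two words of length $s=2kK$. By Lemma \ref{norm}(iii), the second is obtained from the first by deleting $j=\lfloor s/100\rfloor$ letters and inserting $j$ letters. For a given $\sigma$, the number of possible $\sigma'$ is therefore at most
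\[
\binom sj^2\,2^j\le2^{(2\cdot0.081+0.01)s}\le2^{s/4}=2^{kK/2}.
\]
Here we used that the binary entropy of $1/100$ is less than $0.081$. Since there are $2^{kK}$ prescriptions, we can select at least $2^{kK/2}$ minimizers with pairwise different lists of classes.

Let $6r_0$ be the radius of $D$. By Lemma \ref{orbit}, $|\dot\varphi^\cc|\le CR$ along all minimizers. Let $t_*>0$ be so small that $\varphi^\cc$ moves by less than $r_0$ in time $t_*$. By \eqref{global} and the pigeonhole principle, there is $T\in[K/C,T_K]$ such that at least $2^{kK/2}/(1+T_K/t_*)$ of the selected minimizers have durations in $[T,T+t_*]$.

Suppose that for two of them all the angles differ by less than $r_0$ on $[0,T]$. Extend their loops $\varphi^\cc$ by the constant $O$ up to time $T+t_*$. Corresponding loops then stay within distance $5r_0$ of each other and at distance at least $6r_0$ from $P$. So they are homotopic in $\T^2\setminus\{P\}$, and the two lists of classes coincide. This contradiction proves (ii).

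Finally, $kK/2\ge\kappa\zeta NT_K/(12\mu)$. For large $K$, the number of solutions obtained is therefore at least $e^{\lambda NT_K}\ge e^{\lambda NT}$, with $\lambda=\kappa\zeta\log2/(24\mu)$. Since $T\ge K/C$, the time $T$ can be made arbitrarily large.
\end{proof}

\subsection{Entropy of the finite and the infinite lattice}

We return to \eqref{H}. Replacing $H$ by $-H$ reverses time and preserves both the assumptions and the entropies. So we may suppose that $b=h''(I_*)>0$. The following lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{reduction}
There exist a function $V$ satisfying \eqref{V} and a constant $M_F$, depending only on $w$, $W$ and $I_*$, with the following property. For each $\Lambda$ satisfying Assumption \ref{as1}, there are a partition into cells with $k\ge\kappa N$, integers $\chi_n\in[0,3\Delta]$ and a number $e_\Lambda$ with $|e_\Lambda|\le(\Delta+1)M_FN$. For all $\delta,R>0$ there is $\eps_1>0$, independent of $\Lambda$, such that for $0<\eps\le\eps_1$ and $|J-I_*|\le\eps_1$ the substitution
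\[
I_n=J_n+\sqrt{\eps/b}\;p_n,\qquad J_n=J+\chi_n\eps^{1/4},\qquad t_{\mathrm{new}}=\sqrt{\eps b}\;t,
\]
possibly with a shift of some angles by $\pi$, turns \eqref{H} into the system with the Hamiltonian
\[
\eps^{-1}\Big(H-\sum_nh(J_n)\Big)-e_\Lambda .
\]
In a neighborhood of $\{\max_n|p_n|\le R\}$, all $I_n$ belong to $\mathcal I$, and this Hamiltonian coincides with one of the form \eqref{NF} that satisfies \eqref{N1} and \eqref{N2}.
\end{lemma}

We also need a standard passage from orbit segments to an invariant set. Let $d_T$ denote the largest difference of the actions and angles of two solutions over all sites and all times in $[0,T]$.

\begin{lemma}\label{segments}
Let $Z$ be a compact subset of the phase space, and let $Z_\infty$ be the set of points whose entire orbits lie in $Z$. Suppose that for arbitrarily large $T$ there are at least $e^{aT}$ solutions that lie in $Z$ on $[0,T]$ and have mutual $d_T$-distances at least $r_0$. Then, for every $t>0$, at least $e^{at}$ sets of $d_t$-diameter less than $r_0$ are needed to cover $Z_\infty$. In particular, $\htop(Z_\infty)\ge a$.
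\end{lemma}

\begin{proof}
By compactness, $Z_\infty$ is not empty. Take a cover by $q$ such sets, and enlarge them slightly so that they are open. Again by compactness, there is an integer $j$ such that their union contains every point whose orbit stays in $Z$ during $[-jt,jt]$. The points that stay in $Z$ during $[0,(j+1)t]$ can be covered by a finite number $q_0$ of sets of $d_{(j+1)t}$-diameter less than $r_0$.

Label a solution on $[0,T]$ by members of the second cover at times $0$ and $T-(j+1)t$, and by members of the first cover at the multiples of $t$ in $[jt,T-jt]$. Solutions with the same labels have $d_T$-distance less than $r_0$. Hence $e^{aT}\le q_0^2\,q^{T/t}$. Letting $T\to\infty$ gives $q\ge e^{at}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A1}]
Take $V$ and $M_F$ from Lemma \ref{reduction}, then $\delta,\zeta,\lambda,r_0,R$ from Proposition \ref{main}, and then $\eps_1$ from Lemma \ref{reduction}. The solutions given by the proposition are solutions of \eqref{H} with all actions in $\mathcal I$. Their energy is
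\[
E(J)=\sum_nh(J+\chi_n\eps^{1/4})+\eps(e_\Lambda+\zeta N).
\]
This is a continuous function of $J$, and $E(J)/N=h(J)+O(\eps^{1/4})$ uniformly in $\Lambda$. Since $h'(I_*)\ne0$, there is $\eps_0\le\eps_1$, independent of $\Lambda$, such that for $\eps\le\eps_0$ every $E$ with $|E/N-h(I_*)|\le\eps_0$ equals $E(J)$ for some $J$ with $|J-I_*|\le\eps_1$. In the original time, Lemma \ref{segments} applies with $Z=\{H=E,\ I_n\in\mathcal I\text{ for all }n\}$ and $a=\lambda\sqrt{\eps b}\,N$. This proves the first statement, with $c=\lambda\sqrt b$.

If $\sum I_n$ is a first integral, its value on our solutions is $\sum J_n$, because $\sum p_n(0)=0$. We choose $J=I_*-\eps^{1/4}N^{-1}\sum\chi_n$ and apply Lemma \ref{segments} on the level $\sum I_n=NI_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A2}]
Let $\Lambda=(\Z/L\Z)^d$ with $L\ge4$, so that $\Delta=2d$. By periodic extension, $\mathcal K_\Lambda$ is a subset of $\mathcal K$. The preceding proof and Lemma \ref{segments} give
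\[
\log\mathcal N(r_0,L,T)\ge\lambda\sqrt{\eps b}\;L^d\,T\qquad\text{for all }L\ge4\text{ and }T>0 .
\]
Since $r_0$, $\lambda$ and $\eps_0$ do not depend on $L$, the theorem follows.
\end{proof}

\appendix

\section{Proof of Lemma \ref{reduction}}\label{appA}

\emph{The cells.} Choose a maximal family of disjoint paths on three sites, and call them triples. There is at least one. The connected components of the remaining graph have at most two sites, and each of them is adjacent to a triple. Hence $N\le3k+2\cdot3\Delta k$, that is, $k\ge\kappa N$. Each remaining site is a cell by itself. Since $\Lambda$ has no triangles, a triple contains exactly two edges. Every cell is adjacent to at most $3\Delta$ other cells. So we can color the cells by $0,1,\dots,3\Delta$ in such a way that adjacent cells have different colors. Let $\chi_n$ be the color of the cell that contains $n$.

\emph{The rescaling.} A direct computation shows that, in the variables $(p,\theta)$ and the new time, the system is Hamiltonian with the Hamiltonian stated in the lemma. Put
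\[
\nu_n=\frac{h'(J_n)}{\sqrt{\eps b}},\qquad w_*(\theta)=w(I_*,\theta),\qquad W_*(\theta,\theta')=W(I_*,\theta,I_*,\theta').
\]
By Taylor's formula,
\[
\eps^{-1}\Big(H-\sum_nh(J_n)\Big)=\sum_n\Big(\nu_np_n+\frac12p_n^2+w_*(\theta_n)\Big)+\sum_{n\sim m}W_*(\theta_n,\theta_m)+\sum_\alpha\widetilde G_\alpha .
\]
Here $\widetilde G_\alpha$ depends only on the sites of $\alpha$. It tends to zero in $\mathcal C^2$ on $\{\max_{n\in\alpha}|p_n|\le R+2\}$ as $\eps\to0$ and $J\to I_*$, uniformly in $\alpha$ and $\Lambda$. Multiply $\widetilde G_\alpha$ by a fixed smooth cut-off in each $p_n$, $n\in\alpha$, which equals $1$ for $|p_n|\le R+1$ and $0$ for $|p_n|\ge R+2$. This defines $G_\alpha$, and $\|G_\alpha\|_{\mathcal C^2}\le\delta$ for small $\eps_1$.

\emph{The averaged terms.} For a site, let $F_\alpha$ be $w_*$ minus its mean. For an edge between two cells, let $F_\alpha$ be $W_*$ minus its mean. For an edge inside a triple, let
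\[
F_\alpha=W_*(\theta_n,\theta_m)-\overline W(\theta_m-\theta_n).
\]
If $\overline W''<0$ on $(-\pi/2,\pi/2)$, put $V=\overline W(0)-\overline W$. Otherwise, shift the middle angle of every triple by $\pi$ and put $V=\overline W-\overline W(0)$. By Assumption \ref{as3}, in both cases $V$ satisfies \eqref{V}, and the two averaged terms of a triple add up to a constant minus $U(\varphi^\cc)$. Let $e_\Lambda$ be the sum of all the constants. We obtain the form \eqref{NF}. The bounds on $\|F_\alpha\|_{\mathcal C^1}$ and $e_\Lambda$ hold with $M_F$ a fixed multiple of $\|w_*\|_{\mathcal C^1}+\|W_*\|_{\mathcal C^1}$.

\emph{The oscillating terms.} Up to shifts of the angles, there are only three different functions $F_\alpha$. Truncate their Fourier series with uniform error at most $\delta/2$. Each remaining harmonic has the form $e^{i(j\theta_n+l\theta_m)}$, where $l=0$ for a site. Its frequency is
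\[
\Omega=j\nu_n+l\nu_m=\frac{jh'(J_n)+lh'(J_m)}{\sqrt{\eps b}} .
\]
If $j+l\ne0$, the numerator tends to $(j+l)h'(I_*)\ne0$. The case $j=-l\ne0$ occurs only for edges between different cells. There $\chi_n\ne\chi_m$, so the numerator is at least $b\eps^{1/4}/2$ in absolute value. Thus $|\Omega|\to\infty$ uniformly as $\eps_1\to0$. Writing the harmonic as $e^{i\Omega t}$ times a function of the angles $\theta_n-\nu_nt$ and integrating by parts, we get
\[
\Big|\int_Ye^{i(j\theta_n+l\theta_m)}dt\Big|\le\frac1{|\Omega|}\Big(2+\int_Y\big(|j|\,|\dot\theta_n-\nu_n|+|l|\,|\dot\theta_m-\nu_m|\big)dt\Big).
\]
Since $|Y|\ge1$, $|x|\le1+x^2$, and the set of harmonics is finite and fixed, \eqref{N2} holds for small $\eps_1$. \qed

\section{Proofs of Theorems \ref{B1}, \ref{B2} and \ref{B3}}\label{appB}

\subsection{Lower bounds}

\emph{The DNLS equation.} Put $\psi_n=\sqrt{\rho I_n}\,e^{-i\theta_n}$ and use $\rho t$ as time. Equation \eqref{dnls} takes the form \eqref{H} with $\eps=1/\rho$, $w=0$ and
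\[
h=\pm\tfrac12I^2,\qquad W=I_n+I_m-2\sqrt{I_nI_m}\cos(\theta_n-\theta_m).
\]
Assumptions \ref{as2} and \ref{as3} hold at $I_*=1$, and $\sum I_n$ is a first integral. In the original time, Theorem \ref{A1} gives $\htop\ge\rho\cdot c\rho^{-1/2}N$.

\emph{The rotor lattice.} Put $p_n=\sqrt{2e}\,I_n$ and use $\sqrt{2e}\,t$ as time. We obtain \eqref{H} with $h=\frac12I^2$, $w=0$, $W=1-\cos(\theta_n-\theta_m)$ and $\eps=1/(2e)$, on the energy level $Nh(1)$. Theorem \ref{A1} gives $\htop\ge\sqrt{2e}\cdot c\sqrt\eps\,N=cN$.

\emph{The Klein--Gordon lattice.} In case (i), take action-angle variables for $\frac12p^2+\Phi(q)$, with $\theta=0$ at the right turning point, and define $I_*$ by $h(I_*)=e$. The period is $2\pi/h'$, so Assumption \ref{as2} holds. On the orbit of energy $e$, write $q=Q(\theta)$. The function $Q$ is even and strictly decreasing on $[0,\pi]$, and $Q(\theta+\pi)=-Q(\theta)$. Also, $-Q''=\Phi'(Q)/h'(I_*)^2>0$ for $|\theta|<\pi/2$. We have
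\[
\overline W(\varphi)=\mathrm{const}-\frac1{2\pi}\int_0^{2\pi}Q(\theta)Q(\theta+\varphi)\,d\theta .
\]
Hence $\overline W(\varphi)+\overline W(\varphi+\pi)$ is constant. Integrating by parts twice and using the symmetries of $Q$, we find
\[
\overline W''(\varphi)=\frac1\pi\int_0^{\pi/2}\big(-Q''(\theta)\big)\Big[Q\big(|\varphi-\theta|\big)-Q(\pi-\varphi-\theta)\Big]d\theta .
\]
For $\varphi,\theta\in[0,\pi/2)$ we have $|\varphi-\theta|<\pi-\varphi-\theta\le\pi$, so the integrand is positive. Since $\overline W$ is even, Assumption \ref{as3} holds, and Theorem \ref{A1} applies.

In case (ii), put $q=e^{1/4}\tilde q$ and $p=e^{1/2}\tilde p$, and use $e^{1/4}t$ as time. We obtain the situation of (i) with the potential $\frac14\tilde q^4$, energy $1$ per site, $\eps=e^{-1/2}$ and the additional on-site term $w=\frac a2\tilde q^2$. The period of the quartic oscillator is proportional to the power $-1/4$ of its energy. Theorem \ref{A1} gives $\htop\ge e^{1/4}\cdot c\sqrt\eps\,N=cN$.

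\subsection{Upper bounds}

Let $\mathcal Q=\sum_n\mathcal Q_n$, where $\mathcal Q_n$ is a Riemannian metric on the two-dimensional phase space of site $n$. Suppose that on a compact invariant set the linearized flow satisfies
\begin{equation}\label{growth}
\frac d{dt}\mathcal Q\le2\sum_n\gamma_n\mathcal Q_n
\end{equation}
for some continuous functions $\gamma_n\ge0$. The logarithmic growth rate of the volume on any tangent subspace is the trace of $\frac12\,d\mathcal Q/dt$ on that subspace, so it is at most $2\sum\gamma_n$. By Ruelle's inequality \cite{Rue78}, the entropy of an ergodic measure is at most the sum of its positive Lyapunov exponents. By the variational principle, $\htop$ is the supremum of these entropies. Therefore
\[
\htop\le2\max\sum_n\gamma_n .
\]

For \eqref{rotor} and \eqref{KG} we use the Euclidean metric. For the rotors, \eqref{growth} holds with $\gamma_n=C$. In Theorem \ref{B3}(ii) it holds with $\gamma_n=C(1+q_n^2)$, and $\sum q_n^2\le C\sqrt e\,N$ on the energy level.

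For \eqref{dnls}, let $\xi$ solve the linearized equation. Put $y_n=2\operatorname{Re}(\overline\psi_n\xi_n)$, which is the variation of $|\psi_n|^2$, and take $\mathcal Q_n=|\xi_n|^2+y_n^2$. We have
\[
i\dot\xi_n=\sum_{m:\,m\sim n}(\xi_n-\xi_m)\pm\big(|\psi_n|^2\xi_n+y_n\psi_n\big),\qquad
\frac d{dt}|\psi_n|^2=2\sum_{m:\,m\sim n}\operatorname{Re}\big(i\overline\psi_n\psi_m\big).
\]
It follows that
\[
\frac d{dt}|\xi_n|^2\le2|\xi_n|\Big(|\psi_n||y_n|+\sum_{m:\,m\sim n}|\xi_m|\Big),\qquad
|\dot y_n|\le2\sum_{m:\,m\sim n}\big(|\psi_m||\xi_n|+|\psi_n||\xi_m|\big).
\]
So \eqref{growth} holds with $\gamma_n=C\big(1+|\psi_n|+\sum_{m:\,m\sim n}|\psi_m|\big)$. On the sphere, $\sum|\psi_n|\le\sqrt\rho\,N$. This completes the proofs of the three theorems. \qed

\section{Proof of Lemma \ref{norm}}\label{appC}

The fact that $\|g\|$ depends only on the group element is contained in \cite{BGKM16}. We give the short argument for the free group. It suffices to compare the words $yz$ and $yxx^{-1}z$, where $x$ is a letter. Clearly $\|yxx^{-1}z\|\le\|yz\|$. Conversely, take an optimal deletion in the longer word. If it keeps both $x$ and $x^{-1}$, or neither, it induces a deletion in $yz$ that is no larger. Suppose that it keeps exactly one of them. In the free reduction of the remaining word, this letter cancels with a letter of $y$ or $z$, and the subword between the two represents the identity. Removing both letters therefore leaves a word that represents the identity. So in $yz$ we may delete this partner in place of the deleted letter of $xx^{-1}$, and the number of deletions is unchanged.

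It is now immediate that $\|g^{-1}\|=\|g\|$, $\|gg'\|\le\|g\|+\|g'\|$ and $\|g'gg'^{-1}\|\le\|g\|$, and that $\|g\|=0$ only for the identity. This gives the conjugation invariance and shows that $\dist$ is a metric. Statement (i) holds because deleting a letter changes the degree by one.

For (ii), represent $\T^2$ as the square $[0,2\pi]^2$ with center $P$. Radial projection from $P$ is a Lipschitz deformation retraction of $\T^2\setminus D$ onto the union of the circles $A$ and $B$. A closed curve of length $l$ in this union is freely homotopic to a word with at most $l/2\pi$ letters, and the norm of a word is at most its length.

For (iii), take an optimal deletion in $\ww^{-1}\ww'$. It leaves a word $y^{-1}y'$, where $y$ and $y'$ are subsequences of $\ww$ and $\ww'$. These subsequences contain no inverse letters and are equal in $\mathbb F$. Hence they are the same word. \qed

\end{document}
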